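# Genus two mutation changes the rank of Heegaard Floer homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that genus two mutation can change the total rank of knot Floer homology, and of the Heegaard Floer homology of closed 3-manifolds, over $\mathbb F_2$. The examples can be taken to be hyperbolic knots in $S^3$ and hyperbolic integer homology spheres. This answers a question of Moore and Starkston, disproves the Heegaard Floer case of a conjecture of Baldwin and Sivek, and settles the one case left open in Clarkson's theorem on mutations detected by total rank.

## 1. Introduction

Let $F$ be a closed separating surface of genus two in a 3-manifold. *Genus two mutation* cuts along $F$ and reglues by the hyperelliptic involution $\iota$. If $F$ lies in the complement of a knot in $S^3$, the result is again a knot in $S^3$. Mutation preserves homology, hyperbolic volume, and the Alexander and coloured Jones polynomials [R, DGST].

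Bordered Floer theory computes $\widehat{HF}$ from an action of the mapping class group on modules. Zhan [Zh] proved combinatorially that this action and the resulting 3-manifold invariant are well defined. We determine which mapping classes are invisible to the rank of that invariant. Throughout, coefficients are in $\mathbb F=\mathbb F_2$.

The following was known.

* Mutation along a separating torus by the elliptic involution preserves $\dim\widehat{HF}$ (Hanselman–Rasmussen–Watson [HRW]).
* Conway mutation, which is a composite of genus two mutations, can change bigraded $\widehat{HFK}$ [OS2] but preserves its total dimension (Zibrowius [Zi]).
* In genus at least two, every mapping class other than the identity and the genus two involution $\iota$ changes $\dim\widehat{HF}$ for some embedding of the surface. The involution $\iota$ can redistribute rank among $\mathrm{Spin}^c$ structures (Clarkson [C]).

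Moore and Starkston [MS] found infinitely many genus two mutant pairs with different graded knot Floer homology and the same total dimension, and asked whether the dimension is always preserved. Baldwin and Sivek [BS, §1.4] conjectured that genus two mutation preserves the ranks of $\widehat{HF}$ and of framed instanton homology. They showed that the conjecture, applied to surgeries on knots, would imply mutation invariance of the concordance invariant $\tau$.

**Theorem.**

1. *There are pairs of hyperbolic knots $K,K'\subset S^3$, related by one genus two mutation, for which $|\dim\widehat{HFK}(K)-\dim\widehat{HFK}(K')|$ is arbitrarily large.*
2. *There are genus two mutant knots $J,J'\subset S^3$ such that $\dim\widehat{HF}(S^3_{p/q}(J))\ne\dim\widehat{HF}(S^3_{p/q}(J'))$ for every nonzero rational $p/q$.*
3. *There are pairs of hyperbolic integer homology spheres, related by one genus two mutation, for which the dimensions of $\widehat{HF}$ differ by an arbitrarily large amount.*

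Together with [C], this gives a complete answer in genus at least two.

**Corollary.** *A mapping class of a closed oriented surface of genus at least two preserves $\dim\widehat{HF}$ under all mutations if and only if it is trivial.*

By the pairing theorem, there is also a bordered 3-manifold with genus two boundary whose module $\widehat{CFD}$ is not fixed by $\iota$, even up to ungraded homotopy equivalence.

The proof has two parts. It is easy to change the rank of a *sutured* manifold by mutation, but in the obvious examples the change is undone by exchanging $R_+$ and $R_-$ on one side of $F$. In Section 3 we construct an example in which even the sum over these sign choices changes. In Sections 4 and 5 we recover this sum from ranks of knots in $S^3$ by linear combinations and limits.

No computer calculation is used. The argument proves existence and does not give small diagrams. It does not decide the conjectures about instanton homology or $\tau$.

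## 2. Tools

For a balanced sutured manifold $(M,\gamma)$, put $r(M,\gamma)=\dim SFH(M,\gamma)$. Let $P(M,\gamma)\in\mathbb Z[H_1(M)]$ be the Poincaré polynomial for the $\mathrm{Spin}^c$ grading, defined up to translation. Let $\tilde r(M,\gamma)$ be the dimension with twisted coefficients in the fraction field of $\mathbb F[H_2(M)]$. Thus $\tilde r=r$ when $H_2(M)=0$.

We use these facts from [J1]. The rank is unchanged by reversing the orientation of $M$ or exchanging $R_\pm$. It is $1$ for a product, and $0$ for an irreducible manifold that is not taut. A knot exterior with two meridional sutures gives $\widehat{HFK}$, and a punctured closed manifold with one suture gives $\widehat{HF}$.

We also use Juhász's decomposition theorem and adjunction inequality [J2, Theorem 1.3 and Lemma 3.10; J3, §§4–5]. Suppose that $\chi(R_+)=\chi(R_-)$ on each boundary component. This can be arranged by adding product 1-handles. For a connected nice decomposing surface $S$, there is a number $c(S)$ such that:

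* $SFH$ vanishes in gradings with $\langle c_1,S\rangle<c(S)$;
* the summand with $\langle c_1,S\rangle=c(S)$ is $SFH$ of the decomposed manifold, compatibly with gradings;
* if $\partial S\subset R(\gamma)$, then $c(S)+c(-S)=2\chi(S)$.

Here $c_1$ is taken relative to a fixed boundary trivialization. The decomposition theorem holds with twisted coefficients [Ma, §3.7; AL, Proposition 4.14], and untwisted vanishing implies vanishing over the fraction field. Since $S$ is not closed, $H_2$ of the decomposed manifold injects into $H_2(M)$. So these statements also apply to $\tilde r$.

In particular, $r$ and $\tilde r$ are unchanged by decomposing along product discs, or along product annuli whose boundary curves are homologically nontrivial in $R(\gamma)$.

**Lemma 1.** *Adding two parallel sutures along a curve $c$ that is homologically nontrivial in $R(\gamma)$ multiplies $P$ by $1+[c]$, and doubles $r$ and $\tilde r$.*

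*Proof.* Add product 1-handles to make $\partial M$ connected. Decompose along a pushed-in copy of the original component $R$ of $R(\gamma)$ containing $c$. This horizontal surface is null-homologous relative to $\partial M$, so the decomposition preserves all of $SFH$. The pieces are $(M,\gamma)$ and $R\times I$ with the two new sutures. Two product annuli split the latter into a product and a solid torus with four longitudinal sutures. The solid torus has polynomial $1+[c]$. ∎

**Lemma 2.** *Let $\Pi\subset M$ be a nonseparating pair of pants whose boundary curves are the cores of three different annular components of $R(\gamma)$. If $M_\pm$ are the results of decomposing along $\pm\Pi$, then $\tilde r(M)=\tilde r(M_+)+\tilde r(M_-)$.*

*Proof.* Add pairs of parallel sutures, and then product 1-handles away from the three annuli, to make $\partial M$ connected. This scales all three terms equally. Both orientations of $\Pi$ are nice. On the support of $SFH$ we therefore have
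$$c(\Pi)\le\langle c_1,\Pi\rangle\le-c(-\Pi)=c(\Pi)+2.$$
By parity only the two extreme values occur, and they give $M_+$ and $M_-$. ∎

**Lemma 3.** *Let $c_1\cup\dots\cup c_m\subset M$ be a framed link such that intersection with its components embeds $H_2(M)$ in $\mathbb Z^m$. Let $M_{\mathbf n}$ be the result of integer surgeries $\mathbf n=(n_1,\dots,n_m)$. Then*
$$\lim_{n_m\to\infty}\cdots\lim_{n_1\to\infty}\frac{r(M_{\mathbf n})}{n_1\cdots n_m}=\tilde r(M).$$

*Proof.* Treat one component $c=c_i$ at a time, over $k=\mathbb F(t_1,\dots,t_{i-1})$, where $t_j$ records intersections with $c_j$. It suffices to show that $n$-surgery on $c$ satisfies
$$\dim_k SFH(M_n;k)=n\dim_{k(t)}SFH(M;k(t))+O(1),$$
where $t$ records intersections with $c$.

Regard the exterior of $c$ as a bordered-sutured manifold. A nice diagram gives it a finite-dimensional dg module $\mathcal M$ over the torus algebra, with coefficients in $k$. Gluing in a bordered solid torus gives the filling with one extra puncture, which doubles both sides of the formula.

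With a suitable parametrization, the type D structure of the $n$-surgery solid torus consists of a chain of $n$ generators joined by arrows $\rho_{23}$, and one further generator. The meridional solid torus, twisted by its core, has one generator $y$, with $\delta y=t\rho_{23}\otimes y$; compare [LOT, Chapter 11].

Let $C$ be the corresponding idempotent summand of $\mathcal M\otimes k[t]$, with differential $\partial+t\rho_{23}$. By the twisted pairing theorem [AL, Theorem 4.9], the surgery complex differs from $C/t^nC$ by a bounded number of generators, and the meridional filling gives $C\otimes k(t)$. The formula follows because $k[t]$ is a principal ideal domain. ∎

### Hexagons

A *hexagon* is a disc in $\partial M$ meeting the sutures in three parallel arcs. Its six endpoints have five crossingless matchings. Three of them, $m_0,m_1,m_2$, consist of parallel arcs. They are cyclically ordered by rotation, in a direction determined by the orientation of the disc and independent of the signs of the regions. Call the other two $n_+$ and $n_-$.

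We use bordered-sutured theory for this disc [Za1; Za2, §6; EVZ, §6]. Its algebra has four idempotents, corresponding to $n_\pm$ and to any chosen consecutive pair $m_0,m_1$. It has one further basis element $v\colon m_0\to m_1$.

A manifold with several disjoint hexagons has a dg module over the tensor product of these algebras. Each idempotent summand computes $SFH$ with the corresponding matchings inserted, and the maps $v$ in different hexagons commute. The module is graded by $\mathrm{Spin}^c$ structures relative to the boundary outside the hexagons.

Part (a) below is the bypass triangle, as in [EVZ].

**Lemma 4.** *(a) The complex for the matching $m_2$ is the cone of $v$.*

*(b) Join two hexagons by a 1-handle, using the identification that matches their three arcs and the signs of their regions. Let the sutures run along the handle as six parallel arcs. If both hexagons are parametrized so that their given matching is $m_1$, the new sutured complex is*
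$$C_{n_+n_-}\oplus C_{n_-n_+}\oplus\operatorname{Cone}(C_{01}\oplus C_{10}\to C_{11}).$$
*If the given matching is $m_0$, the last summand is instead $\operatorname{Cone}(C_{00}\to C_{10}\oplus C_{01})$. Subscripts record the inserted matchings, and all maps are given by $v$.*

*Proof.* By the pairing theorem, we need the reduced type D structure of a ball with one or two parametrized discs. We find it by pairing with *caps*, meaning balls that carry a single matching.

Two caps glue to give rank $1$ if their matchings form a single circle, and rank $0$ otherwise. They form a single circle exactly when they are two different $m_i$, or are $n_+$ and $n_-$. Hence the caps $m_1,m_0,n_\mp$ represent the simple modules at $m_0,m_1,n_\pm$. Pairing with them counts generators.

In (a), this gives one generator at $m_0$ and one at $m_1$. Pairing with the cap $m_2$ gives zero, so the arrow between them is present.

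In (b), with given matching $m_1$, the handle identifies $m_1$ with $m_1$. It reverses the cyclic order, so it exchanges $m_0$ and $m_2$. Thus there is one generator at each of $n_+n_-$, $n_-n_+$, $01$, $10$, $11$, and no others. Pairing with the caps $(m_2,m_0)$ or $(m_0,m_2)$ gives zero, so both possible arrows are present. The case of $m_0$ is the same. ∎

## 3. A sutured example

### 3.1 Curves

Let $T=\mathbb R^2/\mathbb Z^2$, $o=(0,0)$ and $o'=(\frac12,\frac12)$. Remove small discs about $o,o'$ to get a surface $G$. Join its boundary circles by a tube to get a genus two surface $F$, and let $e$ be the core of the tube. The map $z\mapsto o'-z$ extends to the hyperelliptic involution $\iota$ of $F$.

A *dividing set* $\Gamma$ is a multicurve with alternating signs on its complementary regions $\Gamma^\pm$. Write $\sigma\Gamma=-\Gamma$ for the result of reversing the signs. We use two kinds.

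* For a straight arc $\xi$ from $o$ to $o'$, a thin band about $\xi$ together with the tube is a punctured torus. Let $X(\xi)$ be its boundary, with this punctured torus negative. Then $\iota X(\xi)=X(\xi)$.
* Two parallel closed straight lines $\ell,\ell'$ separating $o$ from $o'$, together with $e$, cut $F$ into two pairs of pants. For either choice of signs, the resulting dividing set $x$ satisfies $\iota x=-x$ up to isotopy.

Let $X,X_a,X_b$ be of the first kind, for the arcs from $(0,0)$ to
$$(\tfrac12,\tfrac12),\qquad(\tfrac12,-\tfrac12),\qquad(\tfrac32,\tfrac12)$$
respectively. These arcs have pairwise disjoint interiors in $T$. Let $x_a$ be of the second kind, with vertical lines and the negative pants on the side of $o$. Let $x_b$ have horizontal lines and the negative pants on the side of $o'$.

Choose $t_1<t_2<t_3<t_4$ near $\frac14$, and consider the disjoint oriented segments
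$$a\colon(t_4,t_4)\to(t_1,t_1+1),\qquad b\colon(t_2,t_2)\to(t_3+1,t_3).$$
Let $B$ be the band defining $X$. Extend each segment backwards so that it begins by crossing $B$, and stop it when it returns to $B$. Each arc now meets $X$ in three points. Thin neighbourhoods $D_a,D_b$ of the arcs are disjoint hexagons.

In either hexagon, one of the matchings $n_\pm$ cuts $B$ where the arc crosses it. The other adds a negative band along the rest of the arc. The two remaining matchings do both, with the new band starting just to the left or just to the right of the cut, as seen along the arc. Following the bands gives:

| | left | right |
|---|---|---|
| $D_a$ | $x_a$ | $X_a$ |
| $D_b$ | $x_b$ | $X_b$ |

Cutting in one hexagon and adding the band in the other gives $X_a$ or $-x_b$.

Since the two rows have the same pattern, we can orient $F\times[0,1]$ so that the cyclic order on $F\times1$ is $X_i\to X\to x_i$ for both $i=a,b$. On $F\times0$ the order is reversed.

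### 3.2 Thickened surfaces

Let $(\Gamma,\Gamma')$ denote $F\times[0,1]$ with
$$R_+=(\Gamma^-\times0)\cup(\Gamma'^+\times1).$$
Write $h(\Gamma,\Gamma')$ for its rank, which is symmetric in $\Gamma,\Gamma'$, and $P(\Gamma,\Gamma')$ for its polynomial. In polynomials, a curve stands for its homology class.

**Lemma 5.** *Let $X',X''\in\{X,X_a,X_b\}$, and let $x$ be of the second kind, with lines $\ell,\ell'$.*

*(a) $P(X',X')=2$ and $P(x,x)=(1+e)(1+\ell)(1+\ell')$, while $h(X',-X')=h(x,-x)=0$.*

*(b) If the arc defining $X'$ misses $\ell$ and crosses $\ell'$ once, then $P(\pm X',x)=(1+e)(1+\ell)$. This applies to $(X,x_i)$ and $(X_i,x_i)$ for $i=a,b$, and to $(X_a,x_b)$, with any signs.*

*(c) $P(x_b,x_a)=(1+e)^2$.*

*(d) If $X'\ne X''$, then $P(X',\pm X'')=(1+e)(1+d)$, where $d$ is an essential curve in $T$ disjoint from both arcs.*

*Proof.* (a) For $(\Gamma,\Gamma)$, vertical product annuli cut the manifold into thickened pairs of pants, with one extra pair of sutures for each component of $\Gamma$. Apply Lemma 1. For $(\Gamma,-\Gamma)$, the surface $R_+$ has Euler characteristic $-2$ and is homologous, relative to the sutures, to the annuli $\Gamma\times[0,1]$. So the manifold is not taut.

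(b) Decompose along vertical product annuli next to $e$ and $\ell$. The result is $S\times[0,1]$, where $S$ is a four-holed sphere. Two of its vertical boundary annuli carry a pair of parallel sutures. By Lemma 1, removing these pairs removes a factor $(1+e)(1+\ell)$.

Now $R_+$ consists of a pair of pants in $S\times0$ and one in $S\times1$, joined along one vertical annulus. Each pair of pants is a neighbourhood of two boundary circles and an arc between them. The two arcs can be taken disjoint in $S$, and together with the three circles they meet they form a spine of $S$. So $R_+\hookrightarrow S\times[0,1]$ is a homotopy equivalence, and the sutured manifold is a product.

(c) Shift the two sutures parallel to $e$ apart, and decompose along the vertical product annulus between them. Both vertical boundary annuli of $G\times[0,1]$ then carry a pair of sutures. Removing them removes $(1+e)^2$.

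Now $R_+$ consists of a horizontal strip and a vertical strip, each punctured at $o'$, joined along that puncture. The horizontal loop, the vertical loop and the loop about $o'$ freely generate both $\pi_1(R_+)$ and $\pi_1(G)$. So this manifold is also a product.

(d) All the ordered pairs of arcs in question are related by diffeomorphisms, so consider $(X,\pm X_a)$. It lies in a graded exact triangle with $(X,\pm X)$ and $(X,\pm x_a)$. For the minus sign, (a) and (b) give the result.

For the plus sign, they show that the polynomial is $(1+e)(1+d)$, possibly plus twice a monomial. The diffeomorphism $\iota\times\mathrm{id}$ acts by $-1$ on homology, so the polynomial is centrally symmetric. Its odd coefficients show that the centre is the centre of the parallelogram $(1+e)(1+d)$. This is not a lattice point, so the extra term cannot occur. ∎

### 3.3 The four manifolds

Let $g\in\{1,\iota,\sigma,\iota\sigma\}$. The manifold $(X,gX)$ has hexagons $D_a,D_b$ at the bottom and $gD_a,gD_b$ at the top. Join the bottom pair by a handle as in Lemma 4(b), and likewise the top pair. Call the result $N_g$.

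It has two boundary components of genus three, each with $\chi(R_+)=\chi(R_-)$. Mutation along $F\times\frac12$ takes $N_g$ to $N_{\iota g}$. Reversing the signs on the top boundary takes $N_g$ to $N_{\sigma g}$.

**Proposition 6.** $r(N_1)+r(N_\sigma)-r(N_\iota)-r(N_{\iota\sigma})=2$.

*Proof.* The module for the four hexagons gives complexes $C_g(A,A')$, for $A,A'\in\{X,X_a,X_b\}$, computing $SFH(A,gA')$. Regard the maps $v$ as induced by formal arrows $X_i\to X$. Then $C_g$ is contravariant in its first argument and covariant in its second. It extends to formal complexes by taking total complexes. Write $h_g$ for the dimension of its homology.

By Lemma 4(a), we may identify $x_i$ with $\operatorname{Cone}(X_i\to X)$. Put
$$Q=\operatorname{Cone}(X_a\oplus X_b\to X).$$
Ignoring homological shifts,
$$Q\cong\operatorname{Cone}(X_a\to x_b)\simeq\operatorname{Cone}(X\to x_a\oplus x_b).\tag{1}$$

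**Step 1: reduction to $Q$.** By Lemma 4(b), each handle contributes $Q\oplus X_a\oplus(-x_b)$. Consider
$$\Delta=h_1+h_\sigma-h_\iota-h_{\iota\sigma},$$
which is additive in the data at each end.

Suppose that one end has no handle and carries $X_a$ or $-x_b$, while the other end carries either the handle or one of these dividing sets. The first end is preserved by $g_0=\iota$ or $g_0=\iota\sigma$ respectively. Applying $g_0$ to the whole manifold preserves rank, so $h_g=h_{g_0g}$ and $\Delta=0$. By additivity, the quantity in the proposition is $\Delta(Q,Q)$. We show that
$$h_1(Q,Q)=10,\qquad h_{\iota\sigma}(Q,Q)=8,\qquad h_\iota(Q,Q)=h_\sigma(Q,Q)=4.\tag{2}$$

**Step 2: $g=1$ or $\iota\sigma$.** Here $gx_i=x_i$. Put $y=x_a\oplus x_b$. The last description in (1) gives a three-step filtration whose first page is
$$HC_g(y,X)\longrightarrow HC_g(X,X)\oplus HC_g(y,y)\longrightarrow HC_g(X,y).$$
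By Lemma 5, the outer terms each have dimension $8$, and $h_g(y,y)=8+8+4+4=24$.

The map $HC_g(x_i,X)\to HC_g(x_i,x_i)$ goes from dimension $4$ to dimension $8$, and the homology of its cone has dimension $h_g(x_i,X_i)=4$. So it is injective. Similarly, $HC_g(x_i,x_i)\to HC_g(X,x_i)$ is surjective. Hence the first displayed map is injective and the second is surjective, and
$$h_g(Q,Q)=24+h(X,gX)-16.$$
This is $10$ for $g=1$ and $8$ for $g=\iota\sigma$.

**Step 3: gradings.** Write $X_0=X$. For fixed $g$, all the complexes $C_g(X_i,X_j)$ are graded by one affine space over $H_1(F)$, and the maps preserve this grading. Concretely, their $\mathrm{Spin}^c$ structures are identified by inserting homotopies of vector fields in collars of the hexagons.

The map $\iota\times\mathrm{id}$, corrected by isotopies in the two boundary collars, is a diffeomorphism of $(X_i,gX_j)$. It acts on the affine space as reflection in some point $z_{ij}$, possibly half-integral, and the polynomial is symmetric about $z_{ij}$.

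Represent a grading by a vector field with the boundary values for $(X,gX)$. Its image under this reflection is obtained by applying $\iota\times\mathrm{id}$ and attaching two collars. The field on the lower collar depends only on $i$, and the field on the upper collar only on $j$ and $g$. Difference classes supported in disjoint regions add. Taking $z_{00}$ as origin, we get
$$z_{ij}=\lambda_i+\mu_j^g,\qquad\lambda_0=\mu^g_0=0,\tag{3}$$
where $\lambda_i$ does not depend on $g$.

If $g=\iota$ or $\sigma$, then $gx_i=-x_i$, so $C_g(x_i,x_i)$ is acyclic. Two of its four corners, $(X,X)$ and $(X_i,X_i)$, have even-dimensional homology in each grading. The other two have dimension at most one in each grading, so they have the same support. Therefore
$$\mu_i^\iota=\mu_i^\sigma=\lambda_i.\tag{4}$$

From now on, reduce gradings modulo $e$. Put $\alpha=2\lambda_a$ and $\beta=2\lambda_b$. We identify these classes using $g=1$.

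The exact triangle relating $(X,X)$, $(X_i,X)$ and $(x_i,X)$ has dimensions $2,4,4$. So the map between the first two groups is nonzero, and $0$ lies in the support of $(X_i,X)$. By Lemma 5(d), $\alpha$ and $\beta$ are, up to sign, the vertical and horizontal classes of $T$.

The same argument gives $2\mu_a^1=\pm\alpha$. With the plus sign, all four corners of $C_1(x_a,x_a)$ would have homology supported in $\{0,\alpha\}$. But $P(x_a,x_a)$ has three terms modulo $e$. Hence $2\mu_a^1=-\alpha$.

The curve $d$ for the pair $X_a,X_b$ has slope $1$, so its class is $\pm(\alpha+\beta)$ or $\pm(\alpha-\beta)$. In the second case, the four corners of $C_1(x_b,x_a)$ would have supports
$$\{0\},\quad\{0,\beta\},\quad\{0,-\alpha\},\quad\{0,\beta-\alpha\}.$$
Homology would then survive in both gradings $\beta$ and $-\alpha$, contradicting Lemma 5(c). So $d=\pm(\alpha+\beta)$.

**Step 4: $g=\iota$ or $\sigma$.** By (3), (4) and Lemma 5, the nine entries of $C_g(Q,Q)$ have the following supports. Their homology has dimension $2$ in each listed grading, except that the three entries in the first row vanish when $g=\sigma$.

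| entries | support modulo $e$ |
|---|---|
| $(X,X)$; $(X_a,X_a)$; $(X_b,X_b)$ | $\{0\}$; $\{\alpha\}$; $\{\beta\}$ |
| $(X,X_a)$, $(X_a,X)$ | $\{0,\alpha\}$ |
| $(X,X_b)$, $(X_b,X)$ | $\{0,\beta\}$ |
| $(X_a,X_b)$, $(X_b,X_a)$ | $\{0,\alpha+\beta\}$ |

In grading $\alpha+\beta$, only the last two entries contribute. They lie in the same filtration level, so the homology has dimension $4$.

In grading $\alpha$, every entry involving $X_b$ is acyclic. What remains is $C_g(x_a,x_a)$, which is acyclic. The same argument applies to $\beta$.

In grading $0$, use $Q=\operatorname{Cone}(X_a\to x_b)$. The complex $C_g(x_b,x_b)$ is acyclic, and $C_g(X_a,X_a)$ is acyclic in this grading. By Lemma 5(b), each of $C_g(X_a,x_b)$ and $C_g(x_b,X_a)$ has homology of total dimension $4$. The table accounts for all of it in gradings $\alpha$ and $\alpha+\beta$. So all four corners are acyclic in grading $0$.

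Thus $h_g(Q,Q)=4$. This proves (2) and the proposition. ∎

## 4. From the sutured example to a knot

View $T$ as a Heegaard torus of $S^3$, and let $K_0$ be a knot meeting $T$ transversely in exactly $o$ and $o'$. All modifications below take place away from $T$. A prime denotes the result of cutting along $T$ and regluing by $z\mapsto o'-z$. For a link, $\tilde r$ refers to its exterior with two meridional sutures on each component.

**Proposition 7.** *There is a manifold $Y$, obtained from $S^3$ by summing with copies of $S^1\times S^2$ on both sides of $T$, and a knot $K\subset Y$ meeting $T$ in $o,o'$, such that $\tilde r(K)\ne\tilde r(K')$. The nonseparating spheres of the summands can be chosen to meet $K$ in two or three points each.*

We need an elementary fact, which is a case of the classical invariant theory of $O(2)$. Call a sign assignment on a finite set *neutral* if it has equally many plus and minus signs. Call it *compatible* with a perfect matching $\pi$ if matched elements have opposite signs. Let $\chi_\pi$ be the indicator function of compatibility.

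**Lemma 8.** *If $s_0\in\{\pm\}^{2n}$ is neutral, the indicator function of $\{s_0,-s_0\}$ is a rational linear combination of the $\chi_\pi$.*

*Proof.* Let $A=s_0^{-1}(+)$. For $0\le j\le\lfloor n/2\rfloor$, let $f_j$ be the sum of $\chi_\pi$ over matchings with exactly $j$ pairs inside $A$. It vanishes on assignments that are not neutral.

For neutral $s$, let $k$ be the number of minus signs of $s$ in $A$. The value $f_j(s)$ depends only on $\kappa=\min(k,n-k)$, and is nonzero exactly when $j\le\kappa$. By triangularity, the $f_j$ span all functions of $\kappa$. Finally, $\kappa=0$ exactly when $s=\pm s_0$. ∎

*Proof of Proposition 7.*

**Step 1: embedding in $S^3$.** Drill $e\times\frac12$ out of $N_g$, and put two sutures parallel to $e$ on the new torus. Call the result $Z_g$.

Position these two sutures so that both remaining pieces of $e\times[0,1]$ are product annuli. Decomposing along both gives a handlebody, so $\tilde r(Z_g)=r(Z_g)$. Decomposing along just one gives $N_g$ with four extra sutures parallel to $e$. By Lemma 1,
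$$\tilde r(Z_g)=4\,r(N_g).\tag{5}$$

In the exterior of $K_0$, a neighbourhood of $G\cup\partial\nu(K_0)$ is $F\times[0,1]$ with $e\times\frac12$ drilled out. Here $e$ corresponds to a meridian of $K_0$. Add the two 1-handles, one in each complementary region. This embeds $Z_1$ in the exterior of $K_0$, with $Z_1'=Z_\iota$. Its complement consists of two connected manifolds $V_0,V_1$, one on each side of $T$, each with connected boundary.

**Step 2: trivalent graphs.** Give $\partial V_i$ the sutures and signs of the adjacent boundary of $Z_1$. This makes $V_i$ balanced. Choose a Heegaard diagram for it with at least one generator, and puncture every region three times. The new diagram represents a sutured manifold $V_i^\circ$, obtained from $V_i$ by drilling arcs from $R_-$ to $R_+$ and giving each a meridional suture. Its differential is zero. Thus $\tilde r(V_i^\circ)$ is positive, and is unchanged by reversing signs.

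Push $V_i^\circ$ away from $Z_1$, leaving a collar $\partial V_i\times I$ between them. For each suture of $\partial V_i$, join $V_i^\circ$ to $Z_1$ by a product 1-handle across this collar. The resulting sutured manifold $E$ satisfies
$$\tilde r(E)=\tilde r(V_0^\circ)\,\tilde r(V_1^\circ)\,\tilde r(Z_1).\tag{6}$$
The same formula holds after mutation, and after reversing the signs on either side.

The complement of $E$ in $S^3$ consists of $\nu(K_0)$ and one connected piece $H_i$ on each side. The sutures on $\partial H_i$ bound disjoint discs in $H_i$. These are the meridian discs of the drilled arcs, and the annuli (suture)$\,\times I$ cut open by the product 1-handles. The discs cut $H_i$ into the components of $R_\pm(V_i)\times I$. Each component is a handlebody, carries a single sign, and meets at least three discs.

In each component choose a trivalent spine with one leg for each disc. Use a tree if the component is a ball, and otherwise a bridgeless graph with legs attached. Then every edge meridian is homologically nontrivial in $R(\gamma)$. This presents $H_i$ as a neighbourhood of a connected trivalent graph $\mathcal G_i$ with a sign assignment $s_i$ on its vertices. The sutures are meridians of the edges joining opposite signs. Since $\chi(R_+)=\chi(R_-)$ on $\partial H_i$, the assignment $s_i$ is neutral.

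Now let $s$ be any assignment that is neutral on each graph. Choose meridional sutures, at least one on every edge, so that the pair of pants around each vertex $u$ has sign $s(u)$. Keep two meridional sutures on $K_0$. If the resulting system $\gamma$ has $k$ sutures, put
$$w(s)=2^{-k/2}\,\tilde r(E,\gamma).$$
By Lemma 1, this depends only on $s$. Define $w'(s)$ in the same way using $E'$.

By (5), (6) and Lemma 1, the sum of $w-w'$ over the four assignments $(\pm s_0,\pm s_1)$ is a positive multiple of
$$r(N_1)+r(N_\sigma)-r(N_\iota)-r(N_{\iota\sigma}).$$
It is nonzero by Proposition 6. Applying Lemma 8 to each graph, we find perfect matchings $\pi_0,\pi_1$ of the two vertex sets such that
$$\sum_{s\text{ compatible with }\pi_0\cup\pi_1}\bigl(w(s)-w'(s)\bigr)\ne0.\tag{7}$$

**Step 3: a link.** Remove a small ball about every vertex. Glue the boundary spheres in the pairs given by $\pi_0\cup\pi_1$, reversing orientation and matching the three edge ends. Each gluing adds an $S^1\times S^2$ summand on one side of $T$. The edges and $K_0$ form a link $L$, and the glued spheres give disjoint pairs of pants $\Pi_1,\dots,\Pi_p$ in its exterior.

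Put two meridional sutures on $K_0$ and two on each former edge. By Lemma 1, this multiplies $\tilde r(L)$ by a power of two. The boundary curves of the $\Pi_j$ are now cores of distinct annuli of $R(\gamma)$.

Apply Lemma 2 to each $\Pi_j$ in turn. Every choice of orientations gives $E$ with meridional sutures, and the two sides of $\Pi_j$ receive opposite signs. So each compatible assignment $s$ occurs exactly once. Each decomposition adds three sutures whichever orientation is used, so the final number of sutures is independent of $s$. Hence
$$\tilde r(L)=C\sum_{s\text{ compatible}}w(s),\qquad\tilde r(L')=C\sum_{s\text{ compatible}}w'(s),$$
with the same constant $C>0$. By (7), $\tilde r(L)\ne\tilde r(L')$.

**Step 4: a knot.** Every component of $L$ other than $K_0$ lies on one side of $T$. Join it to $K_0$ on that side by Ozsváth and Szabó's knotification [OS1]: remove a small ball centred on each of the two components, and glue the boundary spheres, matching the strands.

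The glued sphere gives a product annulus in the new link exterior, and decomposing along it recovers the old exterior. So $\tilde r$ is unchanged, both before and after mutation. Doing this for every component produces $K$. ∎

## 5. Proof of the Theorem

We use two results of Myers [My, Theorem 1.1 and Lemma 2.1]. Call a Haken manifold other than a ball *excellent* if it is boundary-irreducible, atoroidal and anannular.

* In a compact connected orientable 3-manifold without boundary spheres, every nonempty proper 1-manifold is homotopic, relative to its boundary, to one with excellent exterior.
* A connected union of excellent manifolds along boundary subsurfaces is excellent, provided that these subsurfaces and their complements in the boundary are incompressible, and every component of the gluing surface has negative Euler characteristic.

**Part 1.** Take $K\subset Y$ from Proposition 7, with nonseparating spheres $S_1,\dots,S_m$. Cut the exterior of $K$ along $T$ and all the $S_i$. This leaves two connected pieces. In these pieces choose disjoint arcs, the $i$-th joining the two copies of a point of $S_i$, so that both arc exteriors are excellent.

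The arcs close up to a link $c=c_1\cup\dots\cup c_m$, disjoint from $T\cup K$, with $|c_i\cap S_j|=\delta_{ij}$. The exteriors of $K\cup c$ and $K'\cup c$ are obtained by gluing the two excellent pieces along a twice-punctured torus and spheres with at least three punctures. The rest of the boundary of each piece consists of annuli. All the separating circles are therefore essential in that boundary, so the incompressibility conditions hold. Both link exteriors are excellent, and hence hyperbolic.

Any integer surgery on $c_i$ cancels the $i$-th $S^1\times S^2$ summand. Thus surgery $\mathbf n$ on $c$ turns the two sides of $T$ back into solid tori, with their original meridians. It takes $K,K'$ to knots $K_{\mathbf n},K'_{\mathbf n}$ in $S^3$. By Thurston's Dehn surgery theorem, both are hyperbolic when all the $n_i$ are large.

These knots are genus two mutants, by the usual tubing construction [R, DGST]. Tube the twice-punctured torus along one of the two arcs of $K_{\mathbf n}$. The involution extends over the solid tube, preserving its core, and it is the hyperelliptic involution on the resulting closed surface.

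Finally, $H_2$ of the exterior of $K$ injects into $H_2(Y)$, which is detected by intersections with the $c_i$. The same holds for $K'$. By Lemma 3,
$$\lim_{n_m\to\infty}\cdots\lim_{n_1\to\infty}\frac{\dim\widehat{HFK}(K_{\mathbf n})-\dim\widehat{HFK}(K'_{\mathbf n})}{n_1\cdots n_m}=\tilde r(K)-\tilde r(K')\ne0.$$
This proves Part 1.

**Part 2.** Let $4_1$ be the figure-eight knot. For any knot $K\subset S^3$ and coprime $p\ne0$, $q>0$, we claim that
$$\dim\widehat{HF}(S^3_{p/q}(K\#4_1))=\dim\widehat{HF}(S^3_{p/q}(K))+2q\dim\widehat{HFK}(K).\tag{8}$$

Over $\mathbb F[U,V]$, the knot complex of $4_1$ is the sum of the trivial complex and the Koszul complex $\mathcal K$ on $U,V$. So if $\mathcal C$ is the complex of $K$, that of $K\#4_1$ is $\mathcal C\oplus(\mathcal C\otimes\mathcal K)$.

In the rational surgery formula [OS3], the second summand contributes nothing to the homology of $\widehat B$, because $\mathcal K$ becomes contractible when either variable is set to $1$. Its contribution to $\bigoplus_s\widehat A_s$ is $(\mathcal C\otimes\mathcal K)/(UV)$. Since $\mathcal K$ is a free resolution of $\mathbb F$, this has the homology of two copies of $\mathcal C/(U,V)$. Each $\widehat A_s$ occurs $q$ times in the surgery formula, which proves (8).

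Take $K,K'$ from Part 1, and let $\delta\ne0$ be the difference of their knot Floer dimensions. By [OS3, Proposition 9.6], the dimensions for their $p/q$-surgeries differ by at most $Cq$, with $C$ independent of $p/q$.

Let $J,J'$ be their connected sums with $k$ copies of $4_1$, formed away from the mutation surface. These are genus two mutants, and so are their surgeries of equal slope. By (8), the dimensions for the $p/q$-surgeries on $J,J'$ differ by at least
$$q\left(\tfrac12(5^k-1)|\delta|-C\right).$$
For large $k$ this is positive for every slope.

**Part 3.** Part 2 with slope $1$ gives mutant integer homology spheres $\Sigma,\Sigma'$ with different dimensions of $\widehat{HF}$. Let $\Theta$ be $0$-surgery on the trefoil. Integer surgeries on its dual knot are the $1/n$-surgeries on the trefoil, whose dimensions are $2|n|\pm1$. By Lemma 3, punctured $\Theta$ has $\tilde r=2$.

Sum $\Sigma$ with one copy of $\Theta$ on each side of the mutation surface. After puncturing, the result has $\tilde r=4\dim\widehat{HF}(\Sigma)$, and its mutant has $\tilde r=4\dim\widehat{HF}(\Sigma')$.

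On each side choose a knot that is homotopic to the dual knot in $\Theta$ and has excellent exterior in that side. All integer surgeries on these two knots give mutant pairs of integer homology spheres. By Myers' gluing lemma and Thurston's theorem, both members are hyperbolic for large surgery coefficients. By Lemma 3, the difference of their dimensions is unbounded. ∎
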